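# Resetting in Dynamic Screening and Auctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does private information distort a long-term contract forever? This paper studies profit-maximizing mechanisms when types follow a finite Markov chain with full support and all incentive constraints are imposed. Every optimal mechanism becomes exactly efficient in finite time. This holds at every discount factor, without single crossing or monotonicity, and it extends to auctions with any number of bidders. After each history, some report *resets* an agent's incentive constraints, so the probability that a distortion survives falls geometrically. Full support cannot be weakened to ergodicity: in a four-state example, types two periods apart are independent and yet the distortion never shrinks.

**JEL Codes:** D44; D82; D86.

## 1 Introduction

Sellers, regulators and employers sign long-term contracts with parties whose private circumstances change. To limit the rent earned on information held at the time of signing, the principal distorts trade at later dates. That information grows stale, so one expects the distortions to fade. Whether they do is a basic question in dynamic mechanism design.

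The known answers are partial. With two types, the optimal contract becomes efficient once the high type is reported (Battaglini, 2005). With more types, the usual method keeps only the local incentive constraints, and this method generically fails when types are highly persistent (Battaglini and Lamba, 2019). Garrett, Pavan and Toikka (2018) keep all the constraints. They show that the *average* wedge vanishes, and that allocations themselves converge to efficiency when the parties are sufficiently patient. A zero average leaves room for upward and downward distortions that offset each other forever. To my knowledge, convergence at an arbitrary discount factor has remained open, and no result beyond the local approach is available for several agents.

This paper settles both questions for finitely many types with full support. Suppose there are $n$ agents and all initial and transition probabilities are at least $\varepsilon$. Then every optimal mechanism is efficient from a random date $\tau$ onward, where
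$$\Pr(\tau>t)\le n(1-\varepsilon)^{t+1}.$$
The bound involves neither the discount factor nor the payoffs. Types may be multidimensional, and their evolution may depend on the allocation.

The approach comes from the analysis of intergenerational insurance by Lancia, Russo and Worrall (2024). They summarize history by a promised utility and identify a shock after which the constraint linking the future to the past is slack. The promise is then reset to the value that the planner prefers. Because resetting recurs, they obtain strong convergence without solving for the contract. In screening, the promise is a vector with one entry for each type, and no fixed type need be the one that resets. I show that some type always does, although its identity may change with the history.

The reason is easiest to see with one agent. After any history, ask how much each type would pay to give up his contract and buy the principal's business. Offer the business at the highest of these amounts. One type is willing to accept, and no type gains from the offer. All promised utilities are therefore unchanged, and so are all earlier incentives. The type who accepts acts efficiently, and the principal keeps the extra surplus. An optimal contract must already have exhausted this gain (Proposition 1).

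With several agents this argument breaks down, because changing one agent's continuation disturbs the incentives of the others. I reset the multipliers instead. If every report of an agent attracts a mimic, a Perron eigenvector identifies a part of his multipliers that can be deleted without raising the dual value. One report is then left with no multiplier, at that date or later (Lemma 3). Once every agent has made such a report, the mechanism maximizes surplus (Proposition 2).

Ergodicity alone does not deliver the result. For every discount factor, there is a standard nonlinear pricing problem with four types in which types two periods apart are independent and the expected loss is the same positive number at every date (Proposition 4).

*Literature.* The study of screening with evolving types goes back to Baron and Besanko (1984) and Courty and Li (2000). Pavan, Segal and Toikka (2014) express distortions through impulse responses when local constraints suffice, and Kakade, Lobel and Nazerzadeh (2013) obtain optimal auctions under separability conditions. The closest results are those of Battaglini (2005) and Garrett, Pavan and Toikka (2018). Relative to the first, I allow any finite type space. Relative to the second, I remove the patience requirement and replace convergence in probability by exact efficiency in finite time.

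Several ingredients are borrowed. The vector of promises is due to Fernandes and Phelan (2000). Paying an agent the whole surplus is the principle behind the efficient mechanisms of Bergemann and Välimäki (2010) and Athey and Segal (2013). That some type is undistorted in a finite *static* screening problem is classical (see Guesnerie and Seade, 1982). Multipliers are treated as flows between types by Cai, Devanur and Weinberg (2016) and, in a dynamic setting, by Liu and Psomas (2018). Foss, Shneer, Thomas and Worrall (2018) discuss regeneration arguments in economics.

*Plan of Paper.* Section 2 describes the environment and Section 3 recalls two benchmarks. Sections 4 and 5 establish resetting for one agent and for many. Section 6 derives the rate of convergence, Section 7 gives the four-state example, and Section 8 closes. All proofs are in the Appendix.

## 2 The Model

A principal and $n\ge1$ agents interact at dates $t=0,1,\ldots$ and share a discount factor $\delta\in(0,1)$. At each date the principal chooses an allocation $x\in X$. Agent $i$ observes $y_i=y_i(x)$, which may be his own bundle or the whole allocation. When $n=1$, take $y_1=x$.

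Agent $i$ privately observes a type $\theta_i$ in a finite set $\Theta_i$. If he pays $p_i$, his flow payoff is $v_i(y_i,\theta_i)-p_i$. The principal's flow payoff is $v_0(x)+\sum_ip_i$. Initial types are independent with distributions $\pi_i$. Given current types and the allocation, next period's types are drawn independently from $P_i(\cdot\mid\theta_i,y_i)$.

**Assumption 1.** If $n=1$, then $X$ is a compact metric space and $v_0$, $v_1$ and $P_1$ are continuous in $x$. If $n\ge2$, then $X$ is finite.

**Assumption 2.** There is an $\varepsilon>0$ such that $\pi_i(a)\ge\varepsilon$ and $P_i(a'\mid a,y)\ge\varepsilon$ for all $i,a,a',y$.

The principal commits to a mechanism, and the agents report their types confidentially at each date. An *allocation rule* $m$ selects a lottery over $X$ as a function of current and past reports and past allocations. An agent's *history* at date $t$ is the list $h=(a_0,y_0,\ldots,a_{t-1},y_{t-1})$ of his own reports and observations. Its length is $|h|=t$, and the initial history is $\varnothing$. His payment is a bounded function of $h$ and his current report.

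The restriction on what agents observe is harmless. Further messages would only add incentive constraints (Myerson, 1986), and a payment that depends on the reports of others can be replaced by its expectation given the agent's own information.

Let $U_i(h,a)$ be the expected discounted payoff of agent $i$ after history $h$, when his current type is $a$, he is truthful from now on, and the others are always truthful. Types are Markov and independent across agents, so $U_i(h,a)$ does not depend on whether the reports in $h$ were true. The vector $U_i(h,\cdot)$ is the agent's *promise*.

**Definition 1.** A mechanism is *feasible* if, for each agent, truth-telling is optimal for every type after every history he can reach when the others are truthful, and $U_i(\varnothing,a)\ge0$ for all $a$. It is *optimal* if it maximizes the principal's expected discounted payoff among feasible mechanisms.

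Imposing participation at every date would change nothing, since the principal can take a deposit at date 0 and pay interest on it.

*Preliminaries.* Let $S(x,\theta)=v_0(x)+\sum_iv_i(y_i(x),\theta_i)$ be the flow surplus. The principal's profit is
$$\mathbb E\sum_{t\ge0}\delta^tS(x_t,\theta_t)-\sum_i\sum_a\pi_i(a)U_i(\varnothing,a).\tag{1}$$
Write $P$ for the joint transition law. The first-best value $W$ solves
$$W(\theta)=\max_{x\in X}\Big\{S(x,\theta)+\delta\sum_{\theta'}P(\theta'\mid\theta,x)W(\theta')\Big\}.$$
Fix a maximizer $x^*(\theta)$. The *loss* $\ell(x,\theta)\ge0$ is the amount by which the term in braces falls short of $W(\theta)$, and $x$ is *efficient* at $\theta$ if $\ell(x,\theta)=0$. Write $\ell_t=\ell(x_t,\theta_t)$. Under any allocation rule,
$$\mathbb E_t\sum_{k=t}^{T-1}\delta^kS(x_k,\theta_k)=\delta^tW(\theta_t)-\delta^T\mathbb E_tW(\theta_T)-\mathbb E_t\sum_{k=t}^{T-1}\delta^k\ell_k,\tag{2}$$
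where $\mathbb E_t$ conditions on the past and on the types at date $t$.

## 3 Two Benchmarks

Both benchmarks have one agent. The first describes the contract that follows a reset. The second is the case in which the resetting type is already known.

*First Best.* In a *buyout at price $K$*, the agent pays $K$ once. At that date and every later one, he reports a type $b$, receives $x^*(b)$, and is paid $v_0(x^*(b))$. His flow payoff is then the surplus. Truth-telling is therefore optimal, and type $a$ obtains $W(a)-K$. No first report gives type $a$ more than this.

*Two Types.* Let $v_1(x,\theta)=\theta x$ and $v_0(x)=-x^2/2$. Suppose there are two types $\theta_L<\theta_H$, with exogenous transitions satisfying $P(H\mid H)>P(H\mid L)$, and that quantities are interior. Battaglini (2005) shows that the optimal quantity is efficient once $\theta_H$ has been reported. If the reports at dates $0,\ldots,t$ are all low, then
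$$x_t=\theta_L-(\theta_H-\theta_L)\frac{\pi(H)}{\pi(L)}\left(\frac{P(H\mid H)-P(H\mid L)}{P(L\mid L)}\right)^{t}.\tag{3}$$
This solution rests on knowing which constraint binds. With three or more types, upward and nonlocal constraints may bind in a pattern that varies with the history.

## 4 Optimal Screening of One Agent

Let $n=1$ and drop the subscript. After history $h$, type $a$ would pay up to $W(a)-U(h,a)$ to exchange his contract for a buyout. Let
$$b(h)\in\arg\max_{a\in\Theta}\{W(a)-U(h,a)\},\tag{4}$$
with ties broken by a fixed order.

**Proposition 1.** *Let $n=1$ and let Assumption 1 hold. In every optimal mechanism, almost surely, if $\theta_t=b(h_t)$, then the allocation is efficient at date $t$ and at all later dates.*

When $\theta_t=b(h_t)$, I say that the contract is *reset*. From then on, earlier reports may affect payments but cause no inefficiency. The proposition does not say which constraints bind, or that $b(h)$ is the highest type. It also does not use Assumption 2, whose role is to ensure that $b(h)$ has a chance of being drawn.

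**Remark 1.** The proof leaves the initial promise unchanged. It therefore applies to any mechanism that maximizes surplus given its initial promise. This covers type-dependent outside options and a regulator who puts some weight on the agent's rent. The proof also applies when only deterministic mechanisms are allowed, since a buyout is deterministic.

## 5 Optimal Mechanisms with Many Agents

Let $n\ge2$ and maintain Assumptions 1 and 2. The subscript $i$ is omitted when only one agent is involved.

Let $r(h)$ be the probability that the agent's observations are those in $h$ when he makes the reports in $h$ and the others are truthful. It does not depend on his true types, and $\sum_yr(h,b,y)=r(h)$ for each report $b$. Describe $m$ by the probabilities of allocation sequences given report sequences. Then $r$ and the expected surplus are linear in $m$.

Put $u(h,a)=r(h)U(h,a)$, with $u(h,a)=0$ if $r(h)=0$. The cost to type $a$ of reporting $b$ once, weighted by $r(h)$, is
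$$\begin{aligned}G(h,a,b)={}&u(h,a)-u(h,b)-\sum_yr(h,b,y)\,[v(y,a)-v(y,b)]\\&-\delta\sum_{y,a'}[P(a'\mid a,y)-P(a'\mid b,y)]\,u((h,b,y),a').\end{aligned}\tag{5}$$
Define $C=(1-\delta)^{-1}\max_{i,y,a,b}|v_i(y,a)-v_i(y,b)|$.

**Lemma 1.** *(i) Every feasible mechanism satisfies $G\ge0$ and $|u(h,a)-u(h,b)|\le Cr(h)$. (ii) If $(m,u)$ satisfies $G\ge0$ and $0\le u(h,a)\le Cr(h)$ for every agent, then there are payments that make $m$ feasible with weighted promises $u$.*

To work with finitely many constraints, stop the problem at a date $T\ge1$. Keep (5) for $|h|<T$, and for $|h|=T$ set
$$G(h,a,b)=u(h,a)-u(h,b)+Cr(h).\tag{6}$$
Consider the linear program
$$\Pi_T=\max_{m,u}\ \mathbb E^m\sum_{t<T}\delta^tS(x_t,\theta_t)-\sum_{i,a}\pi_i(a)u_i(\varnothing,a)\quad\text{subject to}\quad G_i\ge0,\ \ u_i(\varnothing,\cdot)\ge0.\tag{P$_T$}$$
By Lemma 1(i), every feasible mechanism truncates to a feasible point of this program.

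*Multipliers.* Attach a multiplier $\lambda(h,a,b)\ge0$ to each constraint $G(h,a,b)\ge0$. For $h=(h^-,b^-,y^-)$, the coefficient of $u(h,a)$ in $\sum\lambda G$ is
$$N_\lambda(h,a)=\sum_b\lambda(h,a,b)-\sum_b\lambda(h,b,a)-\delta\sum_c\lambda(h^-,c,b^-)\,[P(a\mid c,y^-)-P(a\mid b^-,y^-)].\tag{7}$$
For $h=\varnothing$, the last sum is absent. Call $\lambda$ *admissible* if, for every agent and type, $N_\lambda(\varnothing,a)\le\pi(a)$ and $N_\lambda(h,a)=0$ for all $h\ne\varnothing$.

The remaining terms of $\sum\lambda G$ form an expectation. Let $\rho(h,b)>0$ be the product of the initial and transition probabilities of the reports in $(h,b)$, given the observations in $h$. Under truth-telling, $(h,b,y)$ has probability $\rho(h,b)r(h,b,y)$. Define the agent's *virtual payoffs* by
$$\varphi_t=\sum_a\frac{\lambda(h_t,a,\theta_t)}{\rho(h_t,\theta_t)}\,[v(y_t,\theta_t)-v(y_t,a)]\quad(t<T),\qquad\varphi_T=C\sum_a\frac{\lambda(h_T,a,\theta_T)}{\rho(h_T,\theta_T)},$$
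where all variables are his own. Then, for any multipliers,
$$\sum\lambda G=\mathbb E^m\sum_{t\le T}\varphi_t+\sum_{h,a}N_\lambda(h,a)u(h,a).\tag{8}$$
Let
$$L(m,\lambda)=\mathbb E^m\Big[\sum_{t<T}\delta^tS(x_t,\theta_t)+\sum_i\sum_{t\le T}\varphi_{it}\Big],\qquad g(\lambda)=\max_mL(m,\lambda).$$
Thus $g(\lambda)$ is the value to a planner who observes all types and collects the surplus and the virtual payoffs.

**Lemma 2.** *(i) An optimal mechanism exists, and $\Pi_T$ converges to its profit. (ii) If $\lambda$ is admissible and $(m,u)$ is feasible in (P$_T$), then the objective at $(m,u)$ is at most $L(m,\lambda)$. Some admissible $\lambda$ satisfies $g(\lambda)=\Pi_T$.*

Say that a report $b$ *resets* agent $i$ at $h$ if $\lambda_i(h,\cdot,b)=0$ and $\lambda_i$ vanishes at every history that extends $(h,b)$. After such a report, all of his virtual payoffs are zero. The next lemma is the main step.

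**Lemma 3.** *Let $\lambda$ be admissible, and fix an agent $i$ and a history $h$ with $|h|<T$. There is an admissible $\lambda'\le\lambda$ with $g(\lambda')\le g(\lambda)$ under which some report resets agent $i$ at $h$.*

If every report attracts a mimic, then part of the multipliers circulates among the types. A circulation has no effect on the value of the promise inherited from the past. Nor can it help to lower the dual value, because a planner who ignores agent $i$'s constraints chooses a rule that satisfies them once $i$ is paid the planner's payoff. The circulation can therefore be removed until one report attracts no mimic.

**Proposition 2.** *Let $n\ge2$ and let Assumptions 1 and 2 hold. There are functions $b_i$ from agent $i$'s histories to $\Theta_i$ with the following property. Let $\tau_i$ be the first date at which $\theta_{it}=b_i(h_{it})$. In every optimal mechanism, almost surely, the allocation is efficient at all dates $t\ge\max_i\tau_i$.*

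The agents need not reset at the same date. Each does so according to his own history, and his reset is permanent whatever the others report.

## 6 Convergence to the Efficient Allocation

The resetting type is determined before the current type is drawn. By Assumption 2, each agent therefore resets with conditional probability at least $\varepsilon$ at each date.

**Proposition 3.** *Under Assumptions 1 and 2, the following hold in every optimal mechanism.*

*(i) The allocation is almost surely efficient from a stopping time $\tau$ onward, where $\Pr(\tau>t)\le n(1-\varepsilon)^{t+1}$.*

*(ii) $\mathbb E\tau\le(1+\log n)/\varepsilon$. The undiscounted expected loss satisfies $\mathbb E\sum_t\ell_t\le(1+\log n)\max\ell/\varepsilon$.*

*(iii) If the efficient allocation is unique for each type profile, then the law of $(\theta_t,x_t)$ converges geometrically, in total variation, to the invariant law of the first-best economy.*

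For $n=1$, the bound in Part (i) is attained at every date. In the two-type benchmark, take $\pi(H)=P(H\mid L)=\varepsilon<1/2$ and $P(H\mid H)=1-\varepsilon$. By (3), the quantity at date $t$ is distorted with probability exactly $(1-\varepsilon)^{t+1}$.

## 7 Four-State Example

Without Assumption 2, the resetting type in (4) may be one that cannot follow the last report. This section shows that distortions can then be permanent, however quickly the type process mixes.

Let $n=1$, $v_1(x,\theta)=\theta x$, $v_0(x)=-x^2/2$ and $X=[0,A+\Delta+2]$. The type is
$$\theta=A+\Delta k+s,\qquad k,s\in\{0,1\}.$$
For $t\ge1$, the variables $k_t$ are independent fair coins and $s_t=s_{t-1}+k_t\pmod 2$. Initially, $k_0=0$ and $s_0$ is a fair coin. Every two-step transition probability equals $1/4$, so $\theta_{t+2}$ is independent of $\theta_t$. Choose $\Delta>1$ and $A$ such that
$$\frac{(\Delta-1)^2}{2}-\Delta-1>\frac{5}{2(1-\delta)},\qquad A\ge1+\frac{\delta(\Delta+2)}{1-\delta}.\tag{9}$$

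**Proposition 4.** *For any $\delta\in(0,1)$, this economy has an optimal mechanism. In every optimal mechanism, almost surely, $x_t=\theta_t$ for all $t$ if $s_0=1$, and $|x_t-\theta_t|=1$ for all $t$ if $s_0=0$. Hence $\mathbb E\ell_t=1/4$ at every date.*

The current type alone soon reveals nothing about $s_0$, but the current type and the past coins together reveal it exactly. An agent who has lied about $s_0$ can return to truth-telling only by misreporting a coin, and (9) makes that too costly. The principal therefore keeps screening the initial information forever. The distortions are upward and downward equally often, so $\mathbb E[\theta_t-x_t]=0$ for $t\ge1$. A vanishing average wedge thus does not imply efficiency in the long run.

## 8 Conclusion

With finitely many types and full support, optimal dynamic mechanisms are distorted only for a finite time. The result holds at every discount factor and for any number of agents. It follows from a resetting property that can be established without finding the binding constraints.

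Three cases lie outside the analysis. With a continuum of types, the resetting type may have probability zero. If the principal must publish all reports, one agent's multipliers can depend directly on another's reports, and the proof of Lemma 3 no longer applies. Finally, limited liability or unequal discounting would make the buyout infeasible or costly, so a reset need not lead to the first best.

## Appendix (Proofs of Main Results)

**Proof of Proposition 1.** Fix a date $t$. At every history $h$ of length $t$, replace the continuation after the report $b(h)$ by a buyout at the price
$$K(h)=W(b(h))-U(h,b(h)).$$
Leave everything else unchanged. Payments remain bounded.

Type $b(h)$ still obtains $U(h,b(h))$ by telling the truth. A type $a$ who reports $b(h)$ obtains at most $W(a)-K(h)$, which is at most $U(h,a)$ by (4). Truth-telling remains optimal inside the buyout and after all other reports. Hence the best payoff of type $a$ at $h$ is still $U(h,a)$, and truth-telling attains it.

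Decisions before $t$ depend on the continuation only through these best payoffs. The new mechanism is therefore feasible and has the same initial promise. By (1) and (2), profit rises by
$$\mathbb E\Big[\mathbf 1\{\theta_t=b(h_t)\}\sum_{k\ge t}\delta^k\ell_k\Big],$$
evaluated under the original mechanism. Optimality forces this expectation to be zero for every $t$. ∎

**Proof of Lemma 1.** (i) The payoff of type $a$ who reports $b$ at $h$ and is truthful afterward, weighted by $r(h)$, is
$$\sum_y\Big\{r(h,b,y)v(y,a)+\delta\sum_{a'}P(a'\mid a,y)u((h,b,y),a')\Big\}-r(h)p(h,b).\tag{10}$$
For $a=b$, this equals $u(h,b)$. Thus $G(h,a,b)$ is $u(h,a)$ minus (10), and it is nonnegative.

Let $D<\infty$ be the supremum of $U(h,b)-U(h,a)$ over all types and all $h$ with $r(h)>0$. From $G\ge0$,
$$u(h,b)-u(h,a)\le r(h)\,[(1-\delta)C+\delta D].\tag{11}$$
Hence $D\le C$.

(ii) For $r(h)>0$, define $p(h,b)$ by equating (10), at $a=b$, to $u(h,b)$. These payments are bounded. The bounded function $u/r$ solves the recursion for the truthful payoff, so it equals that payoff. The inequalities $G\ge0$ exclude one-shot deviations. The agent faces a discounted dynamic program with state $(h,a)$ and bounded rewards, so they exclude all deviations. Participation holds because $u\ge0$. ∎

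**Proof of Lemma 2.** (i) Let $\Pi^*$ be the supremum of feasible profits. A constant allocation with a sufficiently large initial subsidy is feasible, so (P$_T$) is feasible. Its objective is bounded above, so it has a solution. Truncating feasible mechanisms gives $\liminf_T\Pi_T\ge\Pi^*$.

Take a solution $(m^T,u^T)$ for each $T$. Constraint (6) and backward induction, as in (11), give $|u^T(h,a)-u^T(h,b)|\le Cr^T(h)$. Subtract $\min_au^T(h,a)$ from $u^T(h,\cdot)$ at every history. This leaves $G$ unchanged and does not lower the objective. We may thus assume $0\le u^T\le Cr^T$.

Choose a subsequence along which $\Pi_T$ tends to its upper limit and $(m^T,u^T)$ converges coordinatewise. By Lemma 1(ii), the limit defines a feasible mechanism. By discounting, its profit is $\limsup_T\Pi_T$. Hence this mechanism is optimal and $\Pi_T\to\Pi^*$.

(ii) By (8), the objective plus $\sum_i\sum\lambda_iG_i$ equals
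$$L(m,\lambda)+\sum_{i,a}[N_{\lambda_i}(\varnothing,a)-\pi_i(a)]\,u_i(\varnothing,a)+\sum_i\sum_{h\ne\varnothing,\,a}N_{\lambda_i}(h,a)u_i(h,a).$$
Its supremum over $u$, subject only to $u_i(\varnothing,\cdot)\ge0$, is $L(m,\lambda)$ if $\lambda$ is admissible and $+\infty$ otherwise. The two claims are then weak and strong duality for linear programs. ∎

**Proof of Lemma 3.** Let $t=|h|$. For each report $b$, let $\lambda^b$ consist of $\lambda_i(h,\cdot,b)$ and all of agent $i$'s multipliers at histories extending $(h,b)$, with zeros elsewhere. Put $\lambda^0=\lambda-\sum_b\lambda^b$.

*Step 1: a circulation.* Let $w_b=\sum_a\lambda_i(h,a,b)$. There is a vector $z\ge0$ with $\max_bz_b=1$ such that
$$\sum_b\lambda_i(h,a,b)z_b=z_aw_a\quad\text{for every }a.\tag{12}$$
If some $w_b=0$, take the unit vector at $b$. Otherwise, the matrix with entries $\lambda_i(h,a,b)/w_b$ is column-stochastic and has a nonzero fixed vector $f\ge0$. Take $z_b$ proportional to $f_b/w_b$.

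Set $\mu=\sum_bz_b\lambda^b$. Then $N_\mu(h,\cdot)=0$ by (7) and (12). At any history extending $(h,b)$, we have $N_\mu=z_bN_{\lambda_i}=0$. At all other histories, $\mu$ does not enter (7). Hence $N_\mu\equiv0$, and $\lambda'=\lambda-\mu$ is nonnegative and admissible. A report with $z_b=1$ resets agent $i$ at $h$ under $\lambda'$. It remains to prove that $g(\lambda')\le g(\lambda)$.

*Step 2: the circulation has nonnegative value.* Fix a complete history $H$ of all types and allocations before date $t$ in which agent $i$'s part is $h$. Let $m^0$ be an optimal continuation rule for the planner after $H$ under the multipliers $\lambda^0$. I claim that the virtual payoffs generated by $\mu$ have nonnegative expectation under $m^0$, given $H$.

Under $\lambda^0$, agent $i$ has no virtual payoffs after $H$. The planner's continuation payoff is therefore
$$\sum_{k=t}^{T-1}\delta^kv_i(y_{ik},\theta_{ik})+Z,\tag{13}$$
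where $Z$ depends only on allocations and the types of the other agents.

Suppose agent $i$ knows $H$, faces $m^0$, and receives $\delta^{-T}Z$ at date $T$ and no other payment. His payoff is then (13). Any reporting strategy, composed with $m^0$, is a rule that the planner could have used. Hence truth-telling is optimal.

Let $r^0$, $u^0$ and $G^0$ be the corresponding objects at $h$ and its extensions, conditional on $H$, with $r^0(h)=1$. Consider a history $h'$ with $|h'|<T$ and $r^0(h')>0$. By Assumption 2, each pair $(h',a)$ has positive probability under truth-telling. Reporting $b$ at that pair alone cannot be profitable, so $G^0(h',a,b)\ge0$. If $r^0(h')=0$, then $G^0(h',a,b)=0$. For $|h'|=T$, the conditional expectation of $Z$ does not depend on the agent's current type. Hence $G^0(h',a,b)=Cr^0(h')\ge0$.

It follows that $\sum\mu G^0\ge0$. Apply identity (8) to $\mu$, conditionally on $H$. Because $N_\mu\equiv0$, the sum $\sum\mu G^0$ is a positive constant times the conditional expectation of the virtual payoffs generated by $\mu$. The constant is the product of the probabilities of the reports in $h$. This proves the claim.

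*Step 3: convexity.* Let $J_b(c)$ be the planner's maximal continuation payoff, given $H$ and $\theta_{it}=b$, under the multipliers $\lambda^0+c\lambda^b$. The other parts $\lambda^{b'}$ are irrelevant after this event. As a maximum of affine functions, $J_b$ is convex.

Let $d_b$ be the expectation under $m^0$ of the virtual payoffs generated by $\lambda^b$, given the same event. Since $m^0$ attains $J_b(0)$, we have $J_b(c)\ge J_b(0)+cd_b$ for $c\ge0$. Convexity gives
$$J_b(1)-J_b(1-z_b)\ge z_bd_b.$$
The planner sees $\theta_{it}$ before choosing $x_t$, so the continuation problem separates across $b$. Replacing $\lambda$ by $\lambda'$ therefore lowers the continuation value at $H$ by at least
$$\sum_b\Pr(\theta_{it}=b\mid H)\,z_bd_b.$$
This is the expectation shown to be nonnegative in Step 2.

The argument applies to every $H$ consistent with $h$. Continuation values at the other complete histories of date $t$, and all payoffs before $t$, are unchanged. Backward induction gives $g(\lambda')\le g(\lambda)$. ∎

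**Proof of Proposition 2.** For each $T$, start from an admissible multiplier with $g=\Pi_T$. Apply Lemma 3 in turn to every agent and every history of length less than $T$. Each application weakly lowers all multipliers, so resets obtained earlier are preserved. The result is an admissible $\lambda^T$ with $g(\lambda^T)\le\Pi_T$ and a resetting report $b_i^T(h)$ at each such history.

The sets $\Theta_i$ are finite and there are countably many histories. Along a subsequence of $T$, each $b_i^T(h)$ is therefore eventually equal to some $b_i(h)$. Define $\tau_i$ from these limits and put $\tau=\max_i\tau_i$.

Take any optimal mechanism, with allocation rule $m^*$, and fix $t$. Let $T>t$ belong to the subsequence and be so large that $b_i^T=b_i$ on histories of length at most $t$. Let $\Pi_T^*$ be the objective of (P$_T$) at the truncation of this mechanism. Then $\Pi^*_T\to\Pi^*$, and Lemma 2(ii) gives $L(m^*,\lambda^T)\ge\Pi_T^*$.

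Let $m'$ follow $m^*$, except that on the event $\{\tau\le t\}$ it uses $x^*$ from date $t$ onward. On that event, all virtual payoffs from date $t$ onward are zero under both rules. By (2),
$$L(m',\lambda^T)-L(m^*,\lambda^T)\ge\delta^t\,\mathbb E[\ell_t\mathbf 1\{\tau\le t\}]-\delta^T(\max W-\min W),$$
where the expectation is under $m^*$. Since $L(m',\lambda^T)\le\Pi_T$,
$$\delta^t\,\mathbb E[\ell_t\mathbf 1\{\tau\le t\}]\le\Pi_T-\Pi_T^*+\delta^T(\max W-\min W).$$
The right side tends to zero by Lemma 2(i). Hence $\ell_t=0$ almost surely on $\{\tau\le t\}$, for every $t$. ∎

**Proof of Proposition 3.** (i) Use the function $b$ in (4) if $n=1$ and the functions in Proposition 2 otherwise. Let $\tau_i$ be the first date at which $\theta_{it}=b_i(h_{it})$, and put $\tau=\max_i\tau_i$. Given the entire past, this equality has probability at least $\varepsilon$ at each date. Thus $\Pr(\tau_i>t)\le(1-\varepsilon)^{t+1}$. Sum over agents and apply Proposition 1 or 2.

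(ii) By Part (i),
$$\mathbb E\tau=\sum_{t\ge0}\Pr(\tau>t)\le\int_0^\infty\min\{1,ne^{-\varepsilon s}\}\,ds=\frac{1+\log n}{\varepsilon}.$$
Losses occur only at the $\tau$ dates before $\tau$.

(iii) Under $x^*$, the type profile is a finite Markov chain with positive transition probabilities. It converges geometrically to its invariant law, uniformly in the initial state. On the event $\{\tau\le\lfloor t/2\rfloor\}$, the economy follows this chain from date $\lfloor t/2\rfloor$ onward. The complementary event has geometrically small probability by Part (i). ∎

**Proof of Proposition 4.** Let $\sigma_t=k_1+\cdots+k_t\pmod2$ and $e_t=1-2\sigma_t$, with $\sigma_0=0$. Given the coins, the type path starting from $s_0=0$ is $\theta_t^0=A+\Delta k_t+\sigma_t$. The path starting from $s_0=1$ is $\theta_t^1=\theta_t^0+e_t$.

*Step 1: an upper bound.* In any feasible mechanism, let $x_t^0$ and $x_t^1$ be the allocations on the two paths, and let $U^0$ and $U^1$ be the initial promises. The agent with $s_0=1$ can report $\theta_t^0$ at every date. Hence
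$$U^1\ge U^0+\mathbb E\sum_t\delta^te_tx_t^0,\qquad U^0\ge0.$$
By (1), profit is at most
$$\tfrac12\,\mathbb E\sum_t\delta^tS(x_t^1,\theta_t^1)+\tfrac12\,\mathbb E\sum_t\delta^t\,[S(x_t^0,\theta_t^0)-e_tx_t^0].\tag{14}$$
The unique pointwise maximizer is $x_t^1=\theta_t^1$ and $x_t^0=\theta_t^0-e_t$, and these quantities lie in $X$. It suffices to implement this allocation with $U^0=0$ and
$$U^1=\Omega:=\mathbb E\sum_t\delta^te_t(\theta_t^0-e_t).$$
Since $\mathbb Ee_t=0$ for $t\ge1$, condition (9) gives $\Omega\ge A-1-\delta(\Delta+2)/(1-\delta)\ge0$.

*Step 2: implementation.* Offer two contracts at date 0. The first is a buyout at the price $W(A+1)-\Omega$.

In the second, the agent pays an entry fee and reports a coin $\hat k_t$ at each date $t\ge1$, with $\hat k_0=0$. Let $\hat\sigma_t$ be the parity of his reports and put $\hat e_t=1-2\hat\sigma_t$. Omitting dates, he receives
$$x=A+\Delta\hat k+\hat\sigma-\hat e\quad\text{and pays}\quad x^2/2+\hat e\,(x-A-\Delta\hat k).$$
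With $d=\Delta(k-\hat k)+s$, his flow payoff is
$$\frac{\theta^2+1}{2}+F,\qquad F=-\hat e\,d-\frac{(d-\hat\sigma)^2}{2}.$$
Only $F$ depends on his reports. If $\hat k=k$, then $F\in[-3/2,1]$. If $\hat k\ne k$, then (9) gives
$$F\le\Delta+1-\frac{(\Delta-1)^2}{2}<-\frac{5}{2(1-\delta)}.$$
From the date of a false report onward, the discounted sum of $F$ is therefore below $-3/[2(1-\delta)]$. Truthful reports of the coins yield at least that amount. Both initial types thus report the coins truthfully in the second contract.

Set the entry fee so that the agent with $s_0=0$ obtains zero. The agent with $s_0=1$ then obtains $\Omega$ from either contract and is willing to take the buyout. The agent with $s_0=0$ rejects the buyout because
$$W(A+1)-W(A)=\mathbb E\sum_t\delta^t\,(e_t\theta_t^0+\tfrac12)>\Omega.$$
Initial types with $k_0=1$ have probability zero, and they obtain at least as much as those with $k_0=0$ and the same $s_0$.

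The direct mechanism that takes an optimal action on behalf of each reported type is feasible and attains the maximum of (14). Every optimal mechanism must therefore use the pointwise maximizer almost surely. Since $\ell(x,\theta)=(x-\theta)^2/2$, it follows that $\mathbb E\ell_t=1/4$. ∎

## References

Athey, S., and I. Segal (2013). "An Efficient Dynamic Mechanism." *Econometrica* 81, 2463–2485.

Baron, D., and D. Besanko (1984). "Regulation and Information in a Continuing Relationship." *Information Economics and Policy* 1, 267–302.

Battaglini, M. (2005). "Long-Term Contracting with Markovian Consumers." *American Economic Review* 95, 637–658.

Battaglini, M., and R. Lamba (2019). "Optimal Dynamic Contracting: The First-Order Approach and Beyond." *Theoretical Economics* 14, 1435–1482.

Bergemann, D., and J. Välimäki (2010). "The Dynamic Pivot Mechanism." *Econometrica* 78, 771–789.

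Cai, Y., N. Devanur and S. M. Weinberg (2016). "A Duality Based Unified Approach to Bayesian Mechanism Design." *Proceedings of STOC*.

Courty, P., and H. Li (2000). "Sequential Screening." *Review of Economic Studies* 67, 697–717.

Fernandes, A., and C. Phelan (2000). "A Recursive Formulation for Repeated Agency with History Dependence." *Journal of Economic Theory* 91, 223–247.

Foss, S., V. Shneer, J. Thomas and T. Worrall (2018). "Stochastic Stability of Monotone Economies in Regenerative Environments." *Journal of Economic Theory* 173, 334–360.

Garrett, D., A. Pavan and J. Toikka (2018). "Robust Predictions in Dynamic Screening." Working paper.

Guesnerie, R., and J. Seade (1982). "Nonlinear Pricing in a Finite Economy." *Journal of Public Economics* 17, 157–179.

Kakade, S., I. Lobel and H. Nazerzadeh (2013). "Optimal Dynamic Mechanism Design and the Virtual-Pivot Mechanism." *Operations Research* 61, 837–854.

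Lancia, F., A. Russo and T. Worrall (2024). "Intergenerational Insurance." *Journal of Political Economy*, doi:10.1086/730206.

Liu, S., and C.-A. Psomas (2018). "On the Competition Complexity of Dynamic Mechanism Design." *Proceedings of SODA*.

Myerson, R. (1986). "Multistage Games with Communication." *Econometrica* 54, 323–358.

Pavan, A., I. Segal and J. Toikka (2014). "Dynamic Mechanism Design: A Myersonian Approach." *Econometrica* 82, 601–653.
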